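\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,mathrsfs,mathtools,booktabs,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
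\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Large deviations for the isothermal Euler system]{Isothermal Euler and Fourier--Cattaneo systems in higher dimensions: a full large-deviation principle and its variational structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a full dynamical large-deviation principle for a stochastic gas whose hydrodynamic limit is the compressible isothermal Euler system, with or without friction, in any dimension $d\ge2$. The bounds match on the whole path space and on arbitrary time intervals, so shocks and vacuum are included. The rate functional is explicit and convex. Without friction it is the smallest peak energy of a subsolution carrying the given density and momentum. For local Gibbs initial data its zeros are exactly the dissipative solutions. In contrast to the Jensen--Varadhan theory of scalar laws, paths of finite cost need not be weak solutions, because a vanishing fraction of fast particles can exert any positive Reynolds stress. In the acoustic limit we obtain a variational structure for the Fourier--Cattaneo system in every dimension $d\ge2$.
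\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

When a diffusion equation arises from a particle system, the cost of deviating from it is a functional that characterises the equation and reveals its gradient structure \cite{DG,KOV,ADPZ,MPR}. Montefusco, Sharma and Tse \cite{MST} proposed to treat hyperbolic systems in the same way. From the velocity-reversal process of Kac \cite{Kac} they derived a variational structure for the Fourier--Cattaneo (FC) system
\begin{equation}\label{eq:FC}
 \partial_t\varrho+\Div j=0,\qquad \partial_tj+\nabla\varrho=-\gamma j
\end{equation}
in one dimension. The moment equations of their particles do not close when $d\ge2$, and they left open how to construct a higher-dimensional analogue.

In a gas, collisions close the moment equations. If they conserve momentum and keep the temperature fixed, one expects the isothermal Euler system with friction $\gamma\ge0$,
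\begin{equation}\label{eq:Euler}
 \partial_t\rho+\Div\omega=0,\qquad
 \partial_t\omega+\Div\frac{\omega\otimes\omega}{\rho}+\nabla\rho=-\gamma\omega ,
\end{equation}
whose linearisation at $(\rho,\omega)=(1,0)$ is \eqref{eq:FC}. The question of \cite{MST} thus leads to a basic problem of hydrodynamic limits: \emph{what are the large deviations of a compressible gas on the Euler scale?}

For scalar conservation laws in one dimension, Jensen \cite{Jensen} and Varadhan \cite{Varadhan} showed that the relevant paths are weak solutions, and bounded their cost below by their entropy production of the wrong sign; see also \cite{Mariani,BBMN}, and \cite{BBC} for $d\ge2$. Quastel and Tsai \cite{QT} completed the large-deviation principle for the totally asymmetric exclusion process by using its exact solvability. For the compressible Euler equations, the classical result \cite{OVY} is a law of large numbers up to the first singularity, and a ballistic fluctuation theory has been proposed in physics \cite{DPSY}. In the diffusive scaling that leads to the incompressible Navier--Stokes equations, the known bounds match on a restricted class of paths \cite{QY,GHW}. In this article we solve the problem for a stochastic gas with hydrodynamic limit \eqref{eq:Euler}.

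\subsection{Stochastic model for the Euler system}

Fix $d\ge2$ and $T>0$. Consider $N$ particles with positions $x_i$ in the unit torus $\T^d$ and velocities $v_i\in\R^d$. Divide $\T^d$ into cubic \emph{cells} of side $h$, where $1/h\in\mathbb N$. For $y\in(\R^d)^N$, let $(\Pi y)_i$ be the average of $y_k$ over the particles $k$ in the cell of $x_i$. Thus $\Pi$ is an orthogonal projection depending on $x$. With $\Pi^\perp\coloneqq\Id-\Pi$, the vector $w\coloneqq\Pi^\perp v$ lists the velocities relative to the local centre of mass. The dynamics is
\begin{equation}\label{eq:SDE}
\begin{gathered}
 dx=v\,dt,\qquad dv=(\Div_v\bA-\bA v)\,dt+\sqrt{2\bA}\,dW,\\
 \bA\coloneqq\kappa\,\Pi^\perp\operatorname{diag}\bigl(a(w_1),\dots,a(w_N)\bigr)\Pi^\perp+\gamma_N\Pi .
\end{gathered}
\end{equation}
The first term of $\bA$ describes collisions at rate $\kappa$. Each particle is scattered in the rest frame of its cell, and the cell shares the recoil, so that its momentum is conserved. The second term is a Langevin friction on the centre of mass of each cell. The stationary law is $\pi\coloneqq(dx\,\mm(v)\,dv)^{\otimes N}$, where $\mm$ is the standard Gaussian density.

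The basic example of a collision law is
\begin{equation}\label{eq:example}
 a(w)=|w|^2\Id-w\otimes w+\frac{\Id}{1+|w|^2}.
\end{equation}
Its first two terms rotate the velocity at constant speed, which is a continuous counterpart of Kac's reversal. The last term thermalises the speed. More generally, we allow any smooth, symmetric, positive definite $a$ whose first derivatives grow at most polynomially and which satisfies
\begin{equation}\label{eq:a}
\begin{gathered}
 a(w)\le C(1+|w|^2)\Id,\qquad w\cdot a(w)w\le C,\qquad \Div(a(w)w)\le C,\\
 a(w)^{-1}\le C\,w\otimes w+\iota(w)\Id,
\end{gathered}
\end{equation}
where $\iota\ge0$ is bounded and vanishes at infinity. In words, a fast particle is deflected much more easily than it is slowed down. The collision rule is a version, with velocity-dependent rates, of the multi-particle Langevin dynamics used in fluid simulation \cite{NKG}. For the Euler limit of a related kinetic equation see \cite{KMT}.

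Let $n\coloneqq Nh^d$ be the mean number of particles per cell. The parameters $h$, $\kappa$ and $\gamma_N>0$ depend on $N$, and we assume that
\begin{equation}\label{eq:scaling}
 \kappa\to\infty,\qquad\kappa h^2\to0,\qquad\gamma_N\to\gamma\in[0,\infty),\qquad
 \frac1{\gamma_N}\Bigl(\frac1{\kappa^2}+\frac\kappa n\Bigr)\to0 .
\end{equation}
The first two conditions make the viscosity vanish. If $\gamma>0$, the last one reduces to $\kappa\ll n$, so $n$ may diverge arbitrarily slowly. An example for any $\gamma\ge0$ is $h\sim N^{-1/(d+1)}$, $\kappa=h^{-1/2}$, $\gamma_N=\gamma+h^{1/4}$.

\subsection{Outline of results}

The empirical density, momentum and stress are
\[
 (\rho^N_t,\omega^N_t,M^N_t)\coloneqq\frac1N\sum_{i=1}^N\bigl(1,\,v_i(t),\,v_i(t)\otimes v_i(t)\bigr)\,\delta_{x_i(t)} .
\]
We regard $(\rho^N,\omega^N)$ as an element of $\cX\coloneqq C([0,T];H^{-d}(\T^d;\R^{1+d}))$. Given a path $(\rho,\omega)$, consider all Reynolds stresses $R$ and forces $G$ such that
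\begin{equation}\label{eq:ER}
 \partial_t\rho+\Div\omega=0,\qquad
 \partial_t\omega+\Div\Bigl(\frac{\omega\otimes\omega}\rho+\rho\,\Id+R\Bigr)=G,\qquad R\ge0 .
\end{equation}
With the free energy $\cE(\rho,\omega)\coloneqq\int\bigl(\rho\log\rho+|\omega|^2/(2\rho)\bigr)$, set
\begin{multline}\label{eq:I}
 \sI(\rho,\omega)\coloneqq\inf_{R,G}\ \esssup_{0<t<T}\biggl\{\cE(\rho_t,\omega_t)+\frac12\int\tr R_t\\
 +\int_0^t\!\!\int\frac{|G-\gamma\omega|^2}{4\gamma\rho}+\int_t^T\!\!\int\frac{|G+\gamma\omega|^2}{4\gamma\rho}\biggr\}.
\end{multline}
For $\gamma=0$ the last two terms are replaced by the constraint $G=0$. The definition for measures is given in Section~\ref{sec:rate}.

\begin{theorem}[Large-deviation principle]\label{thm:main}
Let $d\ge2$, assume \eqref{eq:a} and \eqref{eq:scaling}, and let $\bP_N$ be the stationary law of \eqref{eq:SDE}. For every open set $O\subset\cX$ and every closed set $F\subset\cX$,
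\begin{align*}
 \liminf_{N\to\infty}\frac1N\log\bP_N\bigl((\rho^N,\omega^N)\in O\bigr)&\ge-\inf_O\sI,\\
 \limsup_{N\to\infty}\frac1N\log\bP_N\bigl((\rho^N,\omega^N)\in F\bigr)&\le-\inf_F\sI .
\end{align*}
The functional $\sI$ is convex and has compact sublevel sets. The infimum in \eqref{eq:I} is attained whenever it is finite.
\end{theorem}

The proof occupies Sections~\ref{sec:var}--\ref{sec:lower}. In Section~\ref{sec:limits} we deduce the principle for local Gibbs initial data. The resulting functional is a variational formulation of \eqref{eq:Euler}: it vanishes exactly on dissipative solutions, and it bounds the relative energy with respect to a classical solution whenever one exists (Theorem~\ref{thm:hydro}). We then show that $\sI$ $\Gamma$-converges, in the acoustic scaling, to a variational formulation of \eqref{eq:FC} (Theorem~\ref{thm:acoustic}).

\subsubsection*{\textbf{Novelty}}
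To our knowledge, Theorem~\ref{thm:main} is the first large-deviation principle for a compressible Euler system with bounds that match on all paths. The usual obstacle is the approximation of rough weak solutions by regular ones at nearly the same cost. We avoid it by showing that $o(N)$ fast particles can be steered to exert any smooth positive definite stress compatible with the energy balance, at no cost beyond their initial energy (Lemma~\ref{lem:fast} and Proposition~\ref{prop:lower}). The problem then becomes convex, and mollification suffices.

Several ingredients come from earlier work. That $o(N)$ particles can hold a macroscopic energy at finite cost was exploited for Kac's homogeneous collision model in \cite{Heydecker,BBBC}. The physical picture is that of cosmic-ray pressure \cite{DV}. Subsolutions such as \eqref{eq:ER} are central to convex integration \cite{DLS} and to the theory of dissipative solutions \cite{BFH}. Brenier \cite{Brenier} minimised the time integral of the energy over subsolutions, and \eqref{eq:I} with $\gamma=0$ is an analogue with the supremum in time. Our upper bound uses the forward--backward martingales of Lyons and Zheng \cite{LZ}; time reversal also sharpens upper bounds in \cite{GHW}. Our lower bound uses diffusions with prescribed marginals, as in \cite{DG,CL}.

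\subsection{Summary of the notation}\leavevmode

\begin{center}
\begin{tabular}{lll}
\toprule
$h$, $n$, $\kappa$, $\gamma_N$ & Cell side, mean occupation, collision rate, friction & \eqref{eq:scaling}\\
$\Pi$, $w$, $\bA$ & Cell average, relative velocities, diffusion matrix & \eqref{eq:SDE}\\
$u$, $M$, $R$, $G$ & Velocity, total stress, Reynolds stress, force & Def.~\ref{def:sub}\\
$\cA^\pm_J$ & Forward and backward actions on an interval $J$ & \eqref{eq:action}\\
$\Psi(t)$ & Cost of a subsolution as seen from time $t$ & \eqref{eq:Psi}\\
$S_J$, $Z_J^\pm$ & Stratonovich integral and its exponentials & Sec.~\ref{sec:reversal}\\
\bottomrule
\end{tabular}
\end{center}

\smallskip
We write $\Ent(\cdot\,|\,\cdot)$ for the relative entropy, $\Ent(\rho)\coloneqq\Ent(\rho\,|\,dx)$, and $\Div_\pi Y\coloneqq\Div_vY-v\cdot Y$. A field $\xi(t,\cdot)$ on $\T^d$ is identified with the vector $(\xi(t,x_i))_{i\le N}$.

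\section{Solution concepts and variational formulation}\label{sec:var}

\subsection{Solution concept for the particle system}

The coefficients of \eqref{eq:SDE} jump when a particle changes cell, so we first say what a solution is.

\begin{defi}[Transversal solution]
A path is \emph{transversal} if, whenever a coordinate of $x$ lies in $h\mathbb Z$, the corresponding coordinate of $v$ is nonzero. A \emph{solution} of \eqref{eq:SDE} is a weak solution with almost surely transversal paths.
\end{defi}

Along a transversal path the cells change only finitely often in $[0,T]$. The next two statements are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:wp}
Solutions of \eqref{eq:SDE}, possibly stopped, are unique in law. The solution $\bP_N$ with initial law $\pi$ exists and is stationary. Under $\bP_N$, the reversed process $(x(T-t),v(T-t))$ solves \eqref{eq:SDE} with $dx=v\,dt$ replaced by $dx=-v\,dt$.
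\end{prop}

\begin{lem}[Prescribed marginals]\label{lem:marg}
Let $F_t(x,v)$ be a smooth family of probability densities on $(\T^d\times\R^d)^N$, and $b$ a Borel field, with
\[
 \partial_tF+v\cdot\nabla_xF+\Div_v(Fb)=0
\]
in distributions. Put $\Xi\coloneqq\nabla_v\log F+v$ on $\{F>0\}$. Suppose that $\Ent(F_0\,|\,\pi)<\infty$ and that, under $F_t$ and uniformly in $t$, the density of $x$ and each moment of $v,b,\Xi$ are bounded. Then there is a path law $\bQ$ with marginals $F_t$ and
\[
 \Ent(\bQ\,|\,\bP_N)=\Ent(F_0\,|\,\pi)+\frac14\int_0^T\E_{F_t}\bigl[(b+\bA\Xi)\cdot\bA^{-1}(b+\bA\Xi)\bigr]dt .
\]
\end{lem}

The matrix $\bA$ commutes with $\Pi$. Maximising $2y\cdot z-z\cdot\bA z$ over $z$ in the range of $\Pi^\perp$ gives
\begin{equation}\label{eq:inverse}
 \Pi^\perp y\cdot\bA^{-1}\Pi^\perp y\le\frac1\kappa\sum_iy_i\cdot a(w_i)^{-1}y_i .
\end{equation}

\subsection{Variational structure for the Euler system}\label{sec:rate}

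In terms of the total stress, the constraints \eqref{eq:ER} are convex.

\begin{defi}[Subsolution]\label{def:sub}
The quadruple $(\rho,\omega,M,G)$ is a \emph{subsolution} if
\begin{enumerate}
\item $(\rho,\omega)\in\cX$, each $\rho_t$ is a probability measure and each $\omega_t$ a finite vector measure;
\item $(M_t)$ is a measurable family of symmetric-matrix-valued measures with essentially bounded total variation, and $G$ is a finite vector measure on $(0,T)\times\T^d$;
\item $\partial_t\rho+\Div\omega=0$ and $\partial_t\omega+\Div M=G$ in distributions;
\item for almost every $t$, the measure $\left(\begin{smallmatrix}\rho_t&\omega_t^\top\\ \omega_t&M_t-\rho_t\Id\end{smallmatrix}\right)$ is positive semidefinite.
\end{enumerate}
\end{defi}

By taking a Schur complement, (4) means that $\omega_t=u_t\rho_t$ with $u_t\in L^2(\rho_t)$ and that
\[
 R_t\coloneqq M_t-\rho_t\,u_t\otimes u_t-\rho_t\Id\ge0 .
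\]
For an open interval $J\subset(0,T)$ define
\begin{equation}\label{eq:action}
 \cA^\pm_J\coloneqq\sup_{\xi\in C_c^\infty(J\times\T^d;\R^d)}\mathfrak a^\pm(\xi),\qquad
 \mathfrak a^\pm(\xi)\coloneqq\pm\langle\xi,G\rangle+\gamma\int_0^T\bigl(\langle\xi_t,\omega_t\rangle-\langle|\xi_t|^2,\rho_t\rangle\bigr)dt .
\end{equation}
If $\gamma>0$, then $\cA_J^\pm=\int_J\int|G\pm\gamma\omega|^2/(4\gamma\rho)$, understood as $+\infty$ unless $G\ll\rho_t\,dt$ on $J\times\T^d$. If $\gamma=0$, then $\cA^\pm_J$ is $0$ when $G$ vanishes on $J\times\T^d$, and $+\infty$ otherwise. Set
\begin{equation}\label{eq:Psi}
 \Psi(t)\coloneqq\Ent(\rho_t)+\tfrac12\bigl(\tr M_t(\T^d)-d\bigr)+\cA^-_{(0,t)}+\cA^+_{(t,T)} .
\end{equation}
The first two terms add up to $\cE(\rho_t,\omega_t)+\frac12\tr R_t(\T^d)$. The precise meaning of \eqref{eq:I} is
\[
 \sI(\rho,\omega)=\inf\bigl\{\esssup\Psi:(\rho,\omega,M,G)\text{ is a subsolution}\bigr\},\qquad\inf\emptyset=+\infty .
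\]
Since $\Psi(t)$ is convex in the quadruple, $\sI$ is convex.

Suppose that $\esssup\Psi<\infty$. Then both actions are finite on $(0,T)$, and
\begin{equation}\label{eq:work}
 \cA^+_J-\cA^-_J=\int_{J\times\T^d}u\cdot dG .
\end{equation}
The free energy is lower semicontinuous, because
\begin{equation}\label{eq:Edual}
 \cE(\rho,\omega)=\sup_{g,\,\xi\text{ smooth}}\Bigl\{\langle g,\rho\rangle-\int(e^g-1)\,dx+\langle\xi,\omega\rangle-\tfrac12\langle|\xi|^2,\rho\rangle\Bigr\}.
\end{equation}
Consequently,
\begin{equation}\label{eq:everyt}
 \cE(\rho_t,\omega_t)+\cA^-_{(0,t)}+\cA^+_{(t,T)}\le\esssup\Psi\qquad\text{for every }t\in[0,T].
\end{equation}

\begin{rem}[FIR inequality]
Add \eqref{eq:everyt} at times $0$ and $t$, and use $\cA_J^++\cA_J^-\ge\frac\gamma2\int_J\int|u|^2d\rho$. For paths of finite cost this gives
\[
 \cE(\rho_t,\omega_t)+\frac\gamma2\int_0^t\!\!\int|u_s|^2\,d\rho_s\,ds\le\cE(\rho_0,\omega_0)+2\bigl(\sI(\rho,\omega)-\cE(\rho_0,\omega_0)\bigr),
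\]
which is the counterpart of the FIR inequality of \cite{MST}.
\end{rem}

\begin{rem}[Paths of finite cost need not be weak solutions]\label{rem:notweak}
Let $\gamma=0$, and consider a gas at rest with a bounded, nonconstant, time-independent density $\rho$. This is not a weak solution of \eqref{eq:Euler}. The choice $M=\|\rho\|_\infty\Id$ nevertheless shows that $\sI(\rho,0)\le\Ent(\rho)+\frac d2(\|\rho\|_\infty-1)$, for every $T$.
\end{rem}

For a smooth subsolution with $\rho>0$, the usual energy computation gives $\frac d{dt}\cE=\int(u\cdot G+R:\nabla u)\,dx$. If $\Psi$ is finite, \eqref{eq:work} then yields
\begin{equation}\label{eq:Psiprime}
 \Psi'(t)=\frac d{dt}\,\frac12\int\tr R_t\,dx+\int R_t:\nabla u_t\,dx .
\end{equation}
We call a subsolution \emph{regular} if it is smooth on $[0,T]\times\T^d$, $\rho>0$, $R$ is positive definite, and $\Psi$ is a finite constant.

\begin{lem}[Density of regular subsolutions]\label{lem:dense}
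If $\sI(\rho,\omega)<c<\infty$, every neighbourhood of $(\rho,\omega)$ in $\cX$ contains the density and momentum of a regular subsolution with $\Psi\equiv c$.
\end{lem}

\begin{proof}
Take a subsolution with $\esssup\Psi\le c'<c$. Convolve it in space with the heat kernel at a small time. By convexity and translation invariance, the result is a subsolution with $\Psi\le c'$. Its density lies between two positive constants; call the upper one $\rho_{\max}$.

Next convolve in time with a smooth probability density supported in $(-\delta,\delta)$. This gives a smooth subsolution on $[\delta,T-\delta]$. Its function $\Psi$, with the actions taken over $(\delta,t)$ and $(t,T-\delta)$, is at most $c'$ by Jensen's inequality. With $\tau\coloneqq1-2\delta/T$, replace it by
\[
 \bigl(\rho,\ \tau\omega,\ \tau^2M+(1-\tau^2)\rho_{\max}\Id,\ \tau^2G\bigr)(\delta+\tau t,x),\qquad t\in[0,T].
\]
This is a subsolution with Reynolds stress $\tau^2R+(1-\tau^2)(\rho_{\max}-\rho)\Id$. The integrals of $|G|^2/\rho$ and $|\omega|^2/\rho$ are bounded uniformly in $\delta$. Hence the new $\Psi$ is at most $c'+O(\delta)$, which is less than $c$ for small $\delta$.

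Finally, add $\frac2d(c-\Psi(t))\Id$ to $M$. This term is smooth, positive definite and divergence free, and it makes $\Psi\equiv c$. The density and momentum converge to the original ones in $\cX$ when first $\delta$, and then the heat-kernel time, tend to zero.
\end{proof}

\section{Time reversal and the upper bound}\label{sec:upper}

The formula for $\Psi(t)$ has a simple interpretation. To follow a given path, the gas must be in a suitable state at time $t$, which has a static cost. From there it must follow the path both forward and backward in time. We make this rigorous with exponential martingales in the two directions.

\subsection{A priori estimates}\label{sec:reversal}

Call a field $\Phi(t,x,v)\in(\R^d)^N$ \emph{admissible} if, for each assignment of particles to cells, it is the restriction of a smooth field. Up to its values at the finitely many cell changes, $\Phi$ is then a semimartingale along the process. For an interval $J$, It\^o's formula gives
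\[
 S_J(\Phi)\coloneqq\int_J\Phi\circ dv=\int_J\Phi\cdot\sqrt{2\bA}\,dW+\int_J\Div_\pi(\bA\Phi)\,dt .
\]
This Stratonovich integral is a limit in probability of trapezoidal sums, so it changes sign when the path is reversed. By Proposition~\ref{prop:wp}, the quantities
\begin{equation}\label{eq:mart}
 \pm S_J(\Phi)-\int_J\Div_\pi(\bA\Phi)\,dt
\end{equation}
are increments of continuous local martingales, forward in time for $+$ and backward for $-$. Both have quadratic variation $2\int_J\Phi\cdot\bA\Phi\,dt$. Define
\[
 Z^\pm_J(\Phi)\coloneqq\exp\Bigl(\pm S_J(\Phi)-\int_J\bigl(\Div_\pi(\bA\Phi)+\Phi\cdot\bA\Phi\bigr)dt\Bigr).
\]
Under $\bP_N$, the conditional mean of $Z_J^+$ given the path before $J$ is at most one, and so is the conditional mean of $Z_J^-$ given the path after $J$. Apply the Cauchy--Schwarz inequality to the square roots of $Z^+_J(-\Phi)Z^-_J(-\Phi)$ and $Z^+_J(\Phi)Z^-_J(-\Phi)$. We obtain
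\begin{align}
 \E\exp\int_J\bigl(\Div_\pi(\bA\Phi)-\Phi\cdot\bA\Phi\bigr)dt&\le1,\label{eq:exp1}\\
 \E\exp\Bigl(S_J(\Phi)-\int_J\Phi\cdot\bA\Phi\,dt\Bigr)&\le1.\label{eq:exp2}
\end{align}

Let $\Omega_L$ be the event $\{\sup_{t\le T}|v(t)|^2\le LN\}$. For a smooth field $\xi(t,x)$ on the torus, $|(\Pi^\perp\xi)_i|\le Ch$. By \eqref{eq:a} and $|w|\le|v|$,
\begin{equation}\label{eq:transfer}
 \Pi^\perp\xi\cdot\bA\Pi^\perp\xi\le C_{\xi,L}\,\kappa h^2N=o(N)\qquad\text{on }\Omega_L .
\end{equation}

\begin{lem}[Exponential tightness]\label{lem:tight}
There is a constant $C$ such that $\limsup_N\frac1N\log\bP_N(\Omega_L^c)\le C-L/4$ for all $L$. Moreover, $(\rho^N,\omega^N)$ is exponentially tight in $\cX$.
\end{lem}

\begin{proof}
Let $n_i$ be the number of particles in the cell of $x_i$. The diagonal blocks of $\Pi^\perp$ are $(1-1/n_i)\Id$, so
\[
 \Div_v(\bA v)=\kappa\sum_i\Bigl(1-\frac1{n_i}\Bigr)\Div(a(w)w)\big|_{w=w_i}+\gamma_N\tr\Pi\le C\kappa N .
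\]
The generator maps $e^{|v|^2/4}$ to $e^{|v|^2/4}\bigl(\frac12\Div_v(\bA v)-\frac14v\cdot\bA v\bigr)$. Hence $\exp(|v|^2/4-C\kappa Nt)$ is a supermartingale, with initial mean $2^{dN/2}$. Apply the maximal inequality on $\lceil\kappa T\rceil$ intervals of length at most $1/\kappa$, and use stationarity. Since $\kappa\le N$ for large $N$, the first claim follows.

On $\Omega_L$, the measures $\rho^N_t$ and $\omega^N_t$ have bounded total variation, so they stay in a compact subset of $H^{-d}$. By the standard criterion for exponential tightness \cite[Chapter~4]{FK}, it remains to control the modulus of continuity of each Fourier coefficient. Those of $\rho^N$ are uniformly Lipschitz on $\Omega_L$. For smooth $\xi(x)$,
\[
 \langle\xi,\omega^N_t-\omega^N_s\rangle=\int_s^t\langle\nabla\xi,M^N_r\rangle\,dr+\frac1NS_{(s,t)}(\xi).
\]
On $\Omega_L$ the first term is $O(t-s)$. The integral $S_{(s,t)}(\xi)$ is half the difference of the two martingale increments \eqref{eq:mart}. By \eqref{eq:transfer}, their quadratic variations are at most $C_{\xi,L}N(t-s)$ on $\Omega_L$. Fix $\eta>0$ and let $\delta$ be small. By the exponential martingale inequality, the probability that $\Omega_L$ holds and $\langle\xi,\omega^N\rangle$ varies by more than $\eta$ within some interval of length $\delta$ is at most $C\delta^{-1}\exp(-N\eta^2/(C_{\xi,L}\delta))$. The exponential rate diverges as $\delta\to0$, as required.
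\end{proof}

\subsection{Local upper bound}

\begin{prop}\label{prop:upper}
Let $(\rho,\omega)\in\cX$, and suppose that
\[
 c\coloneqq-\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\bP_N\bigl(\|(\rho^N,\omega^N)-(\rho,\omega)\|_\cX<\delta\bigr)<\infty .
\]
Then there is a subsolution $(\rho,\omega,M,G)$ with $\esssup\Psi\le c$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:tight}, we can choose $L$, a subsequence, and $\delta_N\to0$ such that the event
\[
 \Omega_L\cap\bigl\{\|(\rho^N,\omega^N)-(\rho,\omega)\|_\cX<\delta_N\bigr\}
\]
has probability at least $e^{-N(c+o(1))}$. Let $\widehat\E$ denote expectation conditioned on this event. By Jensen's inequality,
\begin{equation}\label{eq:Jensen}
 \widehat\E\,Y\le N(c+o(1))+\log\E\,e^Y
\end{equation}
for every random variable $Y$, with $o(1)$ independent of $Y$.

Along a further subsequence, $\widehat\E M^N_t\,dt$ converges narrowly to a measure $M_t\,dt$ with $M_t\ge0$ and $\tr M_t(\T^d)\le L$. The bounds on total variation show that $\rho_t$ is a probability measure and $\omega_t$ a finite measure. The identity $\partial_t\rho^N+\Div\omega^N=0$ passes to the limit.

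\emph{Step 1: local equilibrium.} Fix an interval $J$, a unit vector $e$, a number $\Lambda>0$ and a smooth function $\varphi(t,x)\ge0$. Let $\varphi_i$ be the value of $\varphi$ at the centre of the cell of $x_i$, and put
\[
 y_i\coloneqq\varphi_iV(w_i),\qquad V(w)\coloneqq\frac{(e\cdot w)\,e}{1+|w|^2/\Lambda^2}.
\]
The field $V$ and its divergence are bounded, and $1-3|w|^2/\Lambda^2\le\Div V\le1$. Since $\sum_i1/n_i\le h^{-d}=o(N)$,
\[
 \Div_\pi(\Pi^\perp y)=\sum_i\varphi_i\bigl(\Div V(w_i)-w_i\cdot V(w_i)\bigr)+o(N).
\]
Take $\Phi=\pm k\bA^{-1}\Pi^\perp y$ in \eqref{eq:exp1}, with $k>0$ fixed. By \eqref{eq:inverse} and \eqref{eq:a}, $\Phi\cdot\bA\Phi=O(N/\kappa)$ on $\Omega_L$. Using \eqref{eq:Jensen} and then letting $k\to\infty$, we find that $\frac1N\widehat\E\int_J\Div_\pi(\Pi^\perp y)\,dt\to0$. Therefore
\begin{equation}\label{eq:loceq}
 -\frac{3LT\|\varphi\|_\infty}{\Lambda^2}-o(1)\le\frac1N\widehat\E\int_J\sum_i\varphi_i\Bigl(\frac{(e\cdot w_i)^2}{1+|w_i|^2/\Lambda^2}-1\Bigr)dt\le o(1).
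\end{equation}

\emph{Step 2: positivity of the Reynolds stress.} The weights $\varphi_i$ are constant on cells, and within a cell the mean minimises the sum of squared deviations. For every $z\in\R$ we thus have
\[
 \sum_i\varphi_i(e\cdot v_i-z)^2\ge\sum_i\varphi_i(e\cdot w_i)^2 .
\]
On $\Omega_L$, replacing $\varphi_i$ by $\varphi(t,x_i)$ changes the left side by $O(hN)$. The first inequality in \eqref{eq:loceq}, with $N\to\infty$ and then $\Lambda\to\infty$, gives $e\cdot Me-2z\,e\cdot\omega+z^2\rho\ge\rho$ as measures in space and time. A countable dense set of pairs $(z,e)$ yields Definition~\ref{def:sub}(4).

\emph{Step 3: the force.} Define the distribution $G\coloneqq\partial_t\omega+\Div M$, and let $\xi\in C_c^\infty(J\times\T^d;\R^d)$. Integrating by parts in time,
\[
 \frac1N\widehat\E\,S_J(\xi)=-\widehat\E\int_J\bigl(\langle\partial_t\xi,\omega^N_t\rangle+\langle\nabla\xi,M^N_t\rangle\bigr)dt\longrightarrow\langle\xi,G\rangle .
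\]
Take $\Phi=\pm k\Pi^\perp\xi$ in \eqref{eq:exp2}. By \eqref{eq:transfer} and \eqref{eq:Jensen}, and since $k$ is arbitrary, $\frac1N\widehat\E\,S_J(\Pi^\perp\xi)\to0$. Moreover, $\bA\Pi\xi=\gamma_N\Pi\xi$, $|\Pi\xi|\le|\xi|$, and $v\cdot\Pi\xi=v\cdot\xi+O(hN)$ on $\Omega_L$. It follows that
\begin{equation}\label{eq:Zlim}
 \liminf_{N\to\infty}\frac1N\widehat\E\log Z^\pm_J(\Pi\xi)\ge\mathfrak a^\pm(\xi).
\end{equation}
In particular, \eqref{eq:Jensen} gives $\mathfrak a^+(\xi)\le c$ for all $\xi$. Thus $G$ is bounded on test fields with $|\xi|\le1$, and is a finite measure. We have obtained a subsolution.

\emph{Step 4: the static cost.} Put
\[
 U(w)\coloneqq\frac{|w|^2/2}{1+|w|^2/\Lambda^2},\qquad H(w)\coloneqq\frac{|w|^2}2-U(w)=\frac{|w|^4}{2(\Lambda^2+|w|^2)} .
\]
The function $H$ is convex, being an increasing convex function of $|w|^2$. For $\beta\in(0,1)$ and smooth $g$ with $\int e^gdx=1$, let
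\[
 Y\coloneqq\sum_i\Bigl(g(x_i)+\frac\beta2|v_i|^2-\beta U(w_i)\Bigr)=\sum_ig(x_i)+\frac\beta2|\Pi v|^2+\beta\sum_iH(w_i).
\]
Under $\pi$ and given $x$, the Gaussian vectors $\Pi v$ and $w$ are independent, $\Pi$ has rank at most $dh^{-d}$, and $w=\E[v\,|\,w]$. Jensen's inequality gives
\begin{equation}\label{eq:static}
 \E_\pi e^Y\le(1-\beta)^{-dh^{-d}/2}\Bigl(\int e^{\beta H}\mm\,dv\Bigr)^N .
\end{equation}
The first factor is $e^{o(N)}$. The integral tends to $1$ as $\Lambda\to\infty$, by dominated convergence.

\emph{Step 5: conclusion.} Let $0<t_1<t_2<T$, and let $\xi^-$ and $\xi^+$ be test fields supported in $(0,t_1)\times\T^d$ and $(t_2,T)\times\T^d$. For $t\in(t_1,t_2)$, the variable
\[
 Z^-_{(0,t_1)}(\Pi\xi^-)\;e^{Y(x(t),v(t))}\;Z^+_{(t_2,T)}(\Pi\xi^+)
\]
has mean at most $\E_\pi e^Y$. Indeed, conditioning on the path before $t_2$ removes the last factor, and conditioning on the path after $t_1$ then removes the first. Apply \eqref{eq:Jensen} to its logarithm and average over $t$. By the second inequality in \eqref{eq:loceq}, with $\varphi=1$ and summed over an orthonormal basis, the time average of $\frac1N\widehat\E\sum_iU(w_i)$ is at most $d/2+o(1)$. Use \eqref{eq:Zlim} and \eqref{eq:static}, and let $N\to\infty$, $\Lambda\to\infty$ and $\beta\to1$, in this order. The result is
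\[
 \frac1{t_2-t_1}\int_{t_1}^{t_2}\Bigl(\langle g,\rho_t\rangle+\tfrac12\bigl(\tr M_t(\T^d)-d\bigr)\Bigr)dt+\mathfrak a^-(\xi^-)+\mathfrak a^+(\xi^+)\le c .
\]
Shrink $(t_1,t_2)$ to a Lebesgue point $t$ of $\tr M_t(\T^d)$, and take the supremum over $g$ and $\xi^\pm$. This gives $\Psi(t)\le c$.
\end{proof}

\section{Fast particles and the lower bound}\label{sec:lower}

Throughout this section we fix a regular subsolution. We realise it with two populations. Almost all particles are \emph{thermal} and follow the local Maxwellian of $(\rho,u)$. A fraction $A^{-2}$ are \emph{fast}, with speeds of order $A$, and carry the stress $R$. Collisions drain their energy at a rate of order $\kappa/A^2$, which is small if $A^2$ is a large multiple of $\kappa$. By \eqref{eq:a}, turning these particles is cheap, while changing their speed is expensive. We therefore need to guide them by forces almost orthogonal to their relative velocity.

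\subsection{The two populations}

Write $D_t\coloneqq\partial_t+u\cdot\nabla$ and $f(t,x,v)\coloneqq\rho\,\mm(v-u)$. The continuity equation gives
\begin{equation}\label{eq:logM}
 (\partial_t+v\cdot\nabla_x)\log f=-\Div u+(v-u)\cdot(D_tu+\nabla\log\rho)+(v-u)^{\otimes2}:\nabla u .
\end{equation}
With $b^0\coloneqq D_tu+\nabla\log\rho+((v-u)\cdot\nabla)u$, it follows that
\begin{equation}\label{eq:thermal}
 \partial_tf+v\cdot\nabla_xf+\Div_v(fb^0)=0,\qquad\int b^0f\,dv=G-\Div R .
\end{equation}

For the fast particles we use the coordinates $v=u(t,x)+Ar\theta$, with $r>0$ and $\theta\in\bS^{d-1}$. We write $d\theta$ for the uniform probability measure on the sphere. Constants $C_0$ and $C_0(p)$ are independent of the parameter $\eps$ below. Other constants, including those in $O(\cdot)$, may depend on it.

\begin{lem}[Fast particles]\label{lem:fast}
Let $\eps\in(0,1)$. For all large $A$ there are a smooth family of probability densities $f^A_t$ on $\T^d\times\R^d$ and a Borel field $b^A$ with
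\begin{equation}\label{eq:Vlasov}
 \partial_tf^A+v\cdot\nabla_xf^A+\Div_v(f^Ab^A)=0,
\end{equation}
such that the following hold uniformly in $(t,x)$.
\begin{enumerate}
\item The marginal $\int f^Adv$ is positive and independent of $A$, and $1/C_0\le r\le C_0$ on the support of $f^A$.
\item $\int(v-u)f^Adv=O(1)$ and $\int b^Af^Adv=A^2\Div R+O(1)$.
\item $\Ent(f^A_0\,|\,\mm\,dx\,dv)=\frac{A^2}2\int\tr R_0\,dx+O(\log A)$.
\item Let $\|\cdot\|_p$ be the $L^p$ norm for the conditional law of $v$ given $x$. The norms below are finite for all $p<\infty$, and for $A\ge A_0(\eps,p)$,
\[
 \|\nabla_v\log f^A\|_p\le\frac{C_0(p)}A,\qquad\|b^A\|_p\le C_0(p)A^2,\qquad\|\theta\cdot b^A\|_2\le\eps A .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: the distribution of directions.} Let $\alpha(t)\coloneqq(\int\tr R_t\,dx)^{1/2}$, and let $\mathcal N_R$ be the centred Gaussian density with covariance $R(t,x)$. The function
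\[
 \Gamma(t,x,\theta)\coloneqq\frac{|\bS^{d-1}|}{\alpha^2}\int_0^\infty s^{d+1}\mathcal N_R(s\theta)\,ds
\]
is smooth, positive and even in $\theta$. It satisfies $\alpha^2\int\theta\otimes\theta\,\Gamma\,d\theta=R$, so $\bar\Gamma\coloneqq\int\Gamma\,d\theta$ has integral one. Put
\[
 q\coloneqq\theta\otimes\theta:\nabla u,\qquad g\coloneqq\int\Bigl(q+\frac{\alpha'}\alpha\Bigr)\Gamma\,d\theta .
\]
By \eqref{eq:Psiprime}, $\alpha^2\int g\,dx=\Psi'(t)=0$. This is where the energy balance of a regular subsolution is used. Inverting the Laplacian on $\T^d$, we find smooth vector fields $X_0(t,x)$ and $X_1(t,x)$ with
\[
 \Div X_0=-\partial_t\bar\Gamma-\Div(\bar\Gamma u),\qquad\Div X_1=g .
\]

\emph{Step 2: the density.} Let $\psi$ be the probability density proportional to $\exp(-1/((r-1)(2-r)))$ on $(1,2)$, dilated so that $\int r^2\psi\,dr=1$. Then $\psi'/\psi\in L^p(\psi\,dr)$ for all $p<\infty$. Let $\chi$ be a smooth function with values in $[0,1]$ and compact support in $\{\psi>0\}$, to be chosen in Step 4. Set $\psi_t(r)\coloneqq\psi(r/\alpha)/\alpha$ and $\chi_t(r)\coloneqq\chi(r/\alpha)$, and note that $\partial_t\psi_t=-(\alpha'/\alpha)\,\partial_r(r\psi_t)$. Define
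\[
 \sigma\coloneqq\Gamma\psi_t+\frac d{Ar}\,\theta\cdot K,\qquad K\coloneqq X_0\psi_t+X_1\,\partial_r(r\chi_t\psi_t).
\]
By the support condition on $\chi$, we have $\sigma=\Gamma\psi_t(1+\vartheta/A)$, where $\vartheta$ is independent of $A$ and is bounded, together with its derivatives, on the support of $\psi_t$. For large $A$, $\sigma$ is thus a probability density with respect to $dx\,dr\,d\theta$. Let $f^A\coloneqq\sigma/(|\bS^{d-1}|A^dr^{d-1})$ be the corresponding density in $(x,v)$. By parity in $\theta$, we have $\int Ar\theta\,\sigma\,d\theta=K$ and
\begin{equation}\label{eq:moments}
 \int f^Adv=\bar\Gamma,\qquad\int(v-u)f^Adv=X_0,\qquad\int(v-u)^{\otimes2}f^Adv=A^2R .
\end{equation}
Properties (1) and (3) follow. So does the first bound in (4), because $\nabla_v$ is $A^{-1}$ times the gradient in the variable $r\theta$.

\emph{Step 3: the acceleration.} Define the radial flux and the residual
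\[
 j_r\coloneqq-r\psi_t\bigl(\Gamma q-g(1-\chi_t)\bigr),\qquad
 \Sigma\coloneqq\partial_t\sigma+\Div_x\bigl((u+Ar\theta)\sigma\bigr)+\partial_rj_r .
\]
The spherical mean of $\Sigma$ vanishes:
\begin{align*}
 \int\Sigma\,d\theta={}&\bigl(\partial_t\bar\Gamma+\Div(\bar\Gamma u)+\Div X_0\bigr)\psi_t\\
 &-g\,\partial_r(r\psi_t)+g\,\partial_r(r\chi_t\psi_t)+g\,\partial_r\bigl(r(1-\chi_t)\psi_t\bigr)=0 .
\end{align*}
Since $d\ge2$, the sphere is connected, and we may set $j_\theta\coloneqq-\nabla_\theta\Delta_\theta^{-1}\Sigma$. Then
\[
 \partial_t\sigma+\Div_x\bigl((u+Ar\theta)\sigma\bigr)+\partial_rj_r+\Div_\theta j_\theta=0,
\]
and both fluxes vanish where $\sigma=0$. In the variables $(x,v)$ this is \eqref{eq:Vlasov}, with
\[
 b^A\coloneqq(\partial_t+v\cdot\nabla)u+\frac A\sigma\,(j_r\theta+rj_\theta)\qquad\text{on }\{\sigma>0\}.
\]
Multiplying \eqref{eq:Vlasov} by $v$, integrating in $v$ and using \eqref{eq:moments} proves (2).

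\emph{Step 4: bounds on the acceleration.} The operator $\nabla_\theta\Delta_\theta^{-1}$ is bounded on $L^\infty(\bS^{d-1})$, so $|j_\theta|\le C_0A\psi_t+C(\psi_t+|\partial_r\psi_t|)$. Hence
\[
 |b^A|\le C_0A^2+CA\bigl(1+|\partial_r\psi_t|/\psi_t\bigr),
\]
which gives the second bound in (4). In the radial component, the two terms containing $q$ cancel:
\[
 \theta\cdot b^A=\theta\cdot D_tu+Arq+\frac{Aj_r}\sigma=Ar\,\frac g\Gamma\,(1-\chi_t)+O(1).
\]
The last bound in (4) follows if we choose $\chi$ with $\int(1-\chi)^2\psi\,dr$ small enough.
\end{proof}

\subsection{Cost of the construction}

We now force the $N$ particles to be exactly independent at each time, with the laws just constructed. By Lemma~\ref{lem:marg}, the cost is an expectation under a product measure. No stability theory for \eqref{eq:Euler} is needed.

\begin{prop}\label{prop:lower}
Let $(\rho,\omega,M,G)$ be a regular subsolution, and let $O\subset\cX$ be an open neighbourhood of $(\rho,\omega)$. Then
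\[
 \liminf_{N\to\infty}\frac1N\log\bP_N\bigl((\rho^N,\omega^N)\in O\bigr)\ge-\Psi(0).
\]
\end{prop}

\begin{proof}
Fix $\eps\in(0,1)$, and put $m\coloneqq\lceil\eps N/\kappa\rceil$ and $A\coloneqq\sqrt{N/m}$. With $\eta\coloneqq h+n^{-1/2}+A^{-2}$, the scaling \eqref{eq:scaling} gives
\begin{equation}\label{eq:sizes}
 \frac\kappa{A^2}\to\eps,\qquad\kappa\eta^2\to0,\qquad\frac1{\gamma_N}\Bigl(\frac1{A^4}+\frac{A^2}n\Bigr)\to0 .
\end{equation}
Let $F_t\coloneqq f_t^{\otimes(N-m)}\otimes(f^A_t)^{\otimes m}$. Let $b_i$ be $b^0$ or $b^A$, evaluated at $(t,x_i,v_i)$, according as particle $i$ is thermal or fast. Write $s\coloneqq\nabla_v\log F$, so that $\Xi=s+v$. By \eqref{eq:thermal} and Lemma~\ref{lem:fast}, Lemma~\ref{lem:marg} provides a law $\bQ_N$ with marginals $F_t$. Splitting along $\Pi$ and $\Pi^\perp$ and using \eqref{eq:inverse}, we get
\begin{equation}\label{eq:split}
 \frac1N\Ent(\bQ_N\,|\,\bP_N)\le\frac1N\Ent(F_0\,|\,\pi)+\int_0^T(I_1+I_2+I_3)\,dt,
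\end{equation}
where
\begin{gather*}
 I_1\coloneqq\frac{\E|\Pi b+\gamma_N\Pi\Xi|^2}{4\gamma_NN},\qquad
 I_2\coloneqq\frac1{2\kappa N}\sum_i\E\bigl[b_i\cdot a(w_i)^{-1}b_i\bigr],\\
 I_3\coloneqq\frac\kappa{2N}\sum_i\E\bigl[(\Pi^\perp\Xi)_i\cdot a(w_i)(\Pi^\perp\Xi)_i\bigr].
\end{gather*}
From now on, expectations and $L^p$ norms refer to $F_t$, and all estimates are uniform in $t$. By Lemma~\ref{lem:fast}(3),
\begin{equation}\label{eq:init}
 \frac1N\Ent(F_0\,|\,\pi)\longrightarrow\cE(\rho_0,\omega_0)+\frac12\int\tr R_0\,dx .
\end{equation}

\emph{Step 1: cell averages.} Let $y_k$ be a function of $(x_k,v_k)$. Suppose that its conditional $L^p$ norm given $x_k$ is, for each $p$, $O(1)$ if $k$ is thermal and $O(B)$ if $k$ is fast, where $B\ge1$. Suppose also that $|\sum_k\E[y_k\mathbf1_{x_k\in\mathsf C}]|\le\mu n$ for every cell $\mathsf C$. We claim that, for every $i$ and every $p\ge2$,
\begin{equation}\label{eq:cell}
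 \|(\Pi y)_i\|_p\le C_p\bigl(\mu+(1+B/A)\,n^{-1/2}\bigr).
\end{equation}
Condition on particle $i$, and let $\mathsf C$ be its cell. The other particles are independent, and each lies in $\mathsf C$ with probability comparable to $h^d$. The expected numbers of thermal and fast particles in $\mathsf C$ are thus of order $n$ and $n/A^2$, and both diverge. By Rosenthal's inequality, the centred version of $\sum_{k\ne i}y_k\mathbf1_{x_k\in\mathsf C}$ has $L^{2p}$ norm $O(\sqrt n+B\sqrt n/A)$. The mean of this sum has size at most $\mu n+O(B)$, and the missing term $y_i$ has norm $O(B)$; note that $B\le B\sqrt n/A$ for large $N$. Finally, $n_i-1$ dominates a binomial variable with mean of order $n$, so the conditional $L^{2p}$ norm of $1/n_i$ is $O(1/n)$. H\"older's inequality proves \eqref{eq:cell}.

We apply the claim three times. For $y_k=v_k-u(t,x_k)$ we can take $B=A$ and $\mu=O(A^{-2})$. For $y_k=s_k$, which has conditional mean zero, we can take $B=1$ and $\mu=0$. For $y_k=b_k-(G/\rho)(t,x_k)$ we can take $B=A^2$ and $\mu=O(A^{-2})$, because \eqref{eq:thermal} and Lemma~\ref{lem:fast}(2) give
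\[
 \sum_k\E[y_k\mathbf1_{x_k\in\mathsf C}]=\int_{\mathsf C}\bigl(-(N-m)\Div R+mA^2\Div R+O(m)\bigr)dx=O(n/A^2).
\]
This cancellation says that the fast particles supply the force $-\Div R$ needed by the thermal ones. With $\zeta_i\coloneqq(\Pi v)_i-u(t,x_i)$, we conclude that
\begin{equation}\label{eq:three}
\begin{gathered}
 \|\zeta_i\|_p=O(\eta),\qquad\|(\Pi s)_i\|_p=O(n^{-1/2}),\\
 \|(\Pi b)_i-(G/\rho)(t,x_i)\|_p=O\bigl(A^{-2}+An^{-1/2}+h\|G\|_{C^1}\bigr).
\end{gathered}
\end{equation}

\emph{Step 2: the cost of the force.} By \eqref{eq:three}, $\|(\Pi\Xi)_i-u(t,x_i)\|_2=O(\eta)$. If $\gamma>0$, it follows that
\[
 I_1\longrightarrow\int\frac{|G+\gamma\omega|^2}{4\gamma\rho}\,dx .
\]
If $\gamma=0$, then $G=0$, and $I_1\le C\gamma_N+C\gamma_N^{-1}(A^{-4}+A^2/n)\to0$ by \eqref{eq:sizes}. In both cases $\int_0^TI_1\,dt\to\cA^+_{(0,T)}$.

\emph{Step 3: the cost of steering.} For thermal $i$, the variables $b_i$ and $w_i=v_i-u(t,x_i)-\zeta_i$ have bounded moments. These particles contribute $O(1/\kappa)$ to $I_2$. For fast $i$ we have $w_i=Ar_i\theta_i-\zeta_i$, so Lemma~\ref{lem:fast}(4) yields
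\[
 \|w_i\cdot b_i\|_2\le C_0A\|\theta_i\cdot b_i\|_2+\|\zeta_i\|_4\|b_i\|_4\le(C_0\eps+o(1))A^2 .
\]
Moreover, $|w_i|\to\infty$ in probability, and hence $\E[\iota(w_i)|b_i|^2]\le\|\iota(w_i)\|_2\|b_i\|_4^2=o(A^4)$. By the last inequality in \eqref{eq:a},
\[
 I_2\le O(1/\kappa)+\frac{(C_0\eps^2+o(1))A^4}{\kappa A^2}\le C_0\eps+o(1).
\]

\emph{Step 4: the cost of preventing thermalisation.} We have $(\Pi^\perp\Xi)_i=w_i+s_i-(\Pi s)_i$. For thermal $i$, $w_i+s_i=-\zeta_i$, so these particles contribute $O(\kappa\eta^2)=o(1)$ to $I_3$. For fast $i$, the first two inequalities in \eqref{eq:a} bound the summand by
\[
 C_0+C_0\,\E\bigl[(1+|w_i|^2)\bigl(|s_i|^2+|(\Pi s)_i|^2\bigr)\bigr]\le C_0+O(A^2/n).
\]
Since $\kappa m/N\to\eps$, we obtain $I_3\le C_0\eps+o(1)$.

\emph{Step 5: conclusion.} By \eqref{eq:split}, \eqref{eq:init} and Steps 2--4,
\[
 \limsup_{N\to\infty}\frac1N\Ent(\bQ_N\,|\,\bP_N)\le\Psi(0)+C_0\eps .
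\]
For any event $\mathsf E$, the entropy inequality gives
\begin{equation}\label{eq:entineq}
 \bQ_N(\mathsf E)\log\frac1{\bP_N(\mathsf E)}\le\Ent(\bQ_N\,|\,\bP_N)+\log2 .
\end{equation}
Together with Lemma~\ref{lem:tight}, this shows that $(\rho^N,\omega^N)$ is tight under $\bQ_N$. At a fixed time the particles are independent, and $mA^2=N$. Each Fourier coefficient of $(\rho^N_t,\omega^N_t)$ therefore has variance $O(1/N)$, and its mean converges to the corresponding coefficient of $(\rho_t,\omega_t)$. Hence $\bQ_N((\rho^N,\omega^N)\in O)\to1$. Apply \eqref{eq:entineq} to this event, and let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z\in\cX$, and let $p_N(\delta)$ be the probability that $(\rho^N,\omega^N)$ is at distance less than $\delta$ from $z$. Lemma~\ref{lem:dense} and Propositions~\ref{prop:lower} and~\ref{prop:upper} give
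\[
 -\sI(z)\le\lim_{\delta\to0}\liminf_{N\to\infty}\frac1N\log p_N(\delta)\le\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log p_N(\delta)\le-\sI(z).
\]
Equality of these local rates implies that $\sI$ is lower semicontinuous, that the lower bound holds, and that the upper bound holds for compact sets \cite[Theorem~4.1.11]{DZ}. Exponential tightness extends the upper bound to closed sets and makes the sublevel sets compact \cite[Lemma~1.2.18]{DZ}. Since $c=\sI(z)$ in Proposition~\ref{prop:upper}, the subsolution constructed there attains the infimum. Convexity was noted in Section~\ref{sec:rate}.
\end{proof}

\section{Asymptotic limits}\label{sec:limits}

\subsection{Hydrodynamic limit}

Let $\rho^\circ>0$ be a smooth probability density and $u^\circ$ a smooth vector field. Start the particles independently from the local Maxwellian $\rho^\circ(x)\,\mm(v-u^\circ(x))$, and call the resulting path law $\bP^\circ_N$. Define
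\[
 \ell^\circ(\rho_0,\omega_0)\coloneqq\langle\log\rho^\circ-\tfrac12|u^\circ|^2,\rho_0\rangle+\langle u^\circ,\omega_0\rangle,\qquad
 \sI^\circ(\rho,\omega)\coloneqq\sI(\rho,\omega)-\ell^\circ(\rho_0,\omega_0).
\]
The following is an isothermal version of the solution concept of \cite{BFH}.

\begin{defi}[Dissipative solution]
The path $(\rho,\omega)$ is a \emph{dissipative solution} of \eqref{eq:Euler} if there is a subsolution $(\rho,\omega,M,-\gamma\omega)$ such that, for almost every $t$,
\[
 \cE(\rho_t,\omega_t)+\tfrac12\tr R_t(\T^d)+\gamma\int_0^t\!\!\int|u_s|^2\,d\rho_s\,ds\le\cE(\rho_0,\omega_0).
\]
\end{defi}

\begin{theorem}\label{thm:hydro}
Assume \eqref{eq:a} and \eqref{eq:scaling}.
\begin{enumerate}
\item Under $\bP_N^\circ$, the pair $(\rho^N,\omega^N)$ satisfies the full large-deviation principle in $\cX$, with speed $N$ and good rate functional $\sI^\circ$.
\item $\sI^\circ(\rho,\omega)=0$ if and only if $(\rho,\omega)$ is a dissipative solution with initial datum $(\rho^\circ,\rho^\circ u^\circ)$. In particular, $(\rho^N,\omega^N)$ lies outside any given neighbourhood of the set of these solutions with exponentially small probability.
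\item Suppose that \eqref{eq:Euler} has a smooth solution $(\bar\rho,\bar\rho\bar u)$ on $[0,T]$ with this datum and with $\bar\rho>0$. Then every path of finite cost satisfies, for all $t\in[0,T]$,
\[
 \Ent(\rho_t\,|\,\bar\rho_t)+\frac12\int|u_t-\bar u_t|^2\,d\rho_t\le\sI^\circ(\rho,\omega)\exp\Bigl(2\int_0^t\|\nabla\bar u_s\|_\infty\,ds\Bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Ad }(1): We have $d\bP^\circ_N/d\bP_N=\exp(N\ell^\circ(\rho_0^N,\omega_0^N))$, and $\ell^\circ$ is continuous on $\cX$. The local rates are therefore shifted by $-\ell^\circ$. The density has second moment $e^{O(N)}$, so exponential tightness persists by the Cauchy--Schwarz inequality. We conclude as for Theorem~\ref{thm:main}.

\emph{Ad }(2): For an optimal subsolution, \eqref{eq:everyt} at $t=0$ gives
\[
 \sI^\circ(\rho,\omega)\ge\Ent(\rho_0\,|\,\rho^\circ)+\frac12\int|u_0-u^\circ|^2\,d\rho_0+\cA^+_{(0,T)} .
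\]
Thus $\sI^\circ=0$ forces the stated initial datum and $G=-\gamma\omega$. Under these two conditions, $\ell^\circ(\rho_0,\omega_0)=\cE(\rho_0,\omega_0)$ and $\cA^-_{(0,t)}=\gamma\int_0^t\int|u_s|^2d\rho_s\,ds$. The bound $\esssup\Psi\le\ell^\circ(\rho_0,\omega_0)$ is then exactly the energy inequality of a dissipative solution. This proves both implications.

\emph{Ad }(3): We use the relative-energy argument for weak--strong uniqueness; compare \cite{GSW}. Take an optimal subsolution. Let $\ell_t$ be defined like $\ell^\circ$, with $(\bar\rho_t,\bar u_t)$ in place of $(\rho^\circ,u^\circ)$, and evaluated at $(\rho_t,\omega_t)$. With $z\coloneqq u-\bar u$, put
\[
 \mathcal D(t)\coloneqq\cE(\rho_t,\omega_t)+\tfrac12\tr R_t(\T^d)-\ell_t=\Ent(\rho_t\,|\,\bar\rho_t)+\frac12\int|z|^2d\rho_t+\tfrac12\tr R_t(\T^d).
\]
Test the equations of Definition~\ref{def:sub}(3) with $\log\bar\rho-\frac12|\bar u|^2$ and $\bar u$. By \eqref{eq:logM} for $(\bar\rho,\bar u)$, and since $(\partial_t+\bar u\cdot\nabla)\bar u+\nabla\log\bar\rho=-\gamma\bar u$,
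\[
 \frac{d\ell_t}{dt}=\langle\nabla\bar u,\rho\,z\otimes z+R\rangle-\gamma\int\bar u\cdot z\,d\rho+\langle\bar u,G\rangle .
\]
Write $G=(\phi-\gamma u)\rho$, with $\phi=0$ if $\gamma=0$. From $\Psi(t)\le\sI^\circ+\ell_0$ and \eqref{eq:work} we get, for almost every $t$,
\[
 \mathcal D(t)\le\sI^\circ-\cA^+_{(0,T)}+\int_0^t\!\!\int\bigl(\phi\cdot z-\gamma|z|^2\bigr)d\rho\,ds-\int_0^t\langle\nabla\bar u,\rho\,z\otimes z+R\rangle\,ds .
\]
The third term is at most $\cA^+_{(0,T)}$ by Young's inequality. The last one is at most $2\int_0^t\|\nabla\bar u\|_\infty\mathcal D\,ds$. Gronwall's lemma gives the claim for almost every $t$, and lower semicontinuity extends it to every $t$.
\end{proof}

\subsection{Acoustic limit}

We now return to the FC system. Let $\gamma>0$. For $(\varrho,j)\in\cX$ and $\delta>0$, set $\sI^\delta(\varrho,j)\coloneqq\delta^{-2}\sI(1+\delta\varrho,\delta j)$. Define
\[
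 \sJ(\varrho,j)\coloneqq\frac12\|\varrho_0\|_{L^2}^2+\frac12\|j_0\|_{L^2}^2+\frac1{4\gamma}\|\partial_tj+\nabla\varrho+\gamma j\|^2_{L^2((0,T)\times\T^d)}
\]
if $\partial_t\varrho+\Div j=0$ and $\varrho_0$ has mean zero, and $\sJ\coloneqq+\infty$ otherwise. The first two terms are the cost of the initial datum. The last one vanishes exactly on solutions of \eqref{eq:FC}.

\begin{theorem}[Variational structure for the FC system]\label{thm:acoustic}
As $\delta\to0$, the functionals $\sI^\delta$ $\Gamma$-converge to $\sJ$ in $\cX$.
\end{theorem}

\begin{proof}
\emph{Liminf inequality.} Let $(\varrho^\delta,j^\delta)\to(\varrho,j)$ with $\sI^\delta(\varrho^\delta,j^\delta)\le C$, and take optimal subsolutions $(\rho^\delta,\omega^\delta,M^\delta,G^\delta)$. The two linear constraints in $\sJ$ pass to the limit. The measure $M_t^\delta-\rho_t^\delta\Id$ is positive semidefinite, and its total trace is at most $2C\delta^2$ by \eqref{eq:Psi}. Hence $G^\delta/\delta\to\partial_tj+\nabla\varrho$ in distributions. Use \eqref{eq:everyt} at $t=0$, with test functions $(\delta g,\delta\xi_0)$ in \eqref{eq:Edual} and $\delta\xi$ in \eqref{eq:action}. This gives
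\begin{align*}
 \liminf_{\delta\to0}\sI^\delta(\varrho^\delta,j^\delta)\ge{}&\langle g,\varrho_0\rangle-\tfrac12\|g\|_{L^2}^2+\langle\xi_0,j_0\rangle-\tfrac12\|\xi_0\|_{L^2}^2\\
 &+\langle\xi,\partial_tj+\nabla\varrho+\gamma j\rangle-\gamma\|\xi\|_{L^2}^2 .
\end{align*}
The supremum over $g$, $\xi_0$ and $\xi$ is $\sJ(\varrho,j)$.

\emph{Limsup inequality.} Let $(\varrho,j)$ be smooth with $\sJ(\varrho,j)<\infty$. For small $\delta$, the path $(1+\delta\varrho,\delta j)$ carries a smooth subsolution with $R=0$ and $G=\delta(\partial_tj+\nabla\varrho)+O(\delta^2)$. By \eqref{eq:Psiprime}, $\Psi$ is constant, and $\Psi(0)=\delta^2\sJ(\varrho,j)+O(\delta^3)$. For a general path with $\sJ<\infty$, approximate the initial datum and the source $\partial_tj+\nabla\varrho+\gamma j$ in $L^2$ by smooth functions, keeping the mean of $\varrho_0$ zero. Solve \eqref{eq:FC} with these data and this source. By the $L^2$ energy estimate, the solutions converge to $(\varrho,j)$ in $\cX$, and their values of $\sJ$ converge by construction. A diagonal argument completes the proof.
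\end{proof}

\section{Discussion}

We have identified the large deviations of an isothermal gas on the Euler scale, and derived from them variational structures for the Euler and FC systems in dimension $d\ge2$. When the friction vanishes, the dynamical functional of \cite{MST} degenerates to the values $0$ and $+\infty$. The functional $\sI$ remains nontrivial in this regime, as Remark~\ref{rem:notweak} shows.

Theorem~\ref{thm:hydro} also bears on the selection of solutions after singularities form. Every dissipative solution is approached with probability $e^{-o(N)}$. This includes every weak solution satisfying the global energy inequality, whether or not it obeys a local entropy condition. For this gas, any finer selection must therefore take place at a speed lower than $N$.

The hypotheses limit the scope of the result in several ways. The number of particles per cell diverges, and the temperature is fixed by the collision rule. The lower bound needs $\gamma_N>0$, although $\gamma_N$ may tend to zero. It also needs random initial data, from which the fast particles are drawn. Most importantly, it uses the preference for deflection over slowing down in \eqref{eq:a}, which excludes the constant collision law $a=\Id$. We do not claim that \eqref{eq:I} is the rate functional for that law. Identifying it, and treating collisions that also conserve energy, remain open problems.

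\appendix

\section{Construction of the dynamics and change of measure}\label{app}

We use two published results. \emph{Bulinskaya's lemma} \cite[Chapter~1]{AW} states that a real process on $[0,T]$ with $C^1$ paths and uniformly bounded one-time densities almost surely never meets a given level with zero derivative. In our setting, bounded densities of the positions therefore imply transversality.

The \emph{superposition principle} \cite[Theorem~2.5]{Trevisan} concerns a narrowly continuous curve of probability measures solving a Fokker--Planck equation with Borel coefficients. If the drift and the diffusion matrix are integrable in space and time against this curve, then the curve is the family of marginals of a solution of the martingale problem. The principle is stated in Euclidean space, and applies here after embedding the torus as a product of circles.

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
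Consider two transversal solutions driven by the same Brownian motion, and suppose that they agree up to a stopping time. Their common state at that time determines the cell of each particle during a short subsequent interval. On this interval both solve the same equation with smooth coefficients, since $\bA$ is positive definite. They therefore continue to agree, which proves pathwise uniqueness. The Yamada--Watanabe argument gives uniqueness in law. The same reasoning applies to solutions stopped at a stopping time of the canonical filtration.

For existence, mollify $\bA$ in $x$ at scale $1/k$, and multiply it by the square of a smooth cutoff in $|v|/k$. The resulting matrix $\bA_k$ has a smooth, compactly supported square root. The operators
\[
 L_k^\pm\coloneqq\pm v\cdot\nabla_x+\Div_\pi(\bA_k\nabla_v\,\cdot\,)
\]
are formally adjoint in $L^2(\pi)$, and their Markov semigroups preserve $C_c^\infty$. The semigroups are thus adjoint. Hence $\pi$ is invariant for both, and the two stationary processes are time reversals of each other.

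For fixed $N$, the coefficients are bounded by a polynomial in $v$, uniformly in $k$. Stationarity and Kolmogorov's criterion give tightness as $k\to\infty$. The coefficients converge in $L^2(\pi)$, and every one-time marginal is $\pi$. Approximating the limiting coefficients in $L^2(\pi)$ by bounded continuous functions, we can therefore pass to the limit in the forward and the backward martingale problem. The limit law has marginals $\pi$, so it is transversal by Bulinskaya's lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marg}]
The Fokker--Planck operator of \eqref{eq:SDE} maps $F$ to $-v\cdot\nabla_xF+\Div_v(F\bA\Xi)$. Thus $F$ solves the Fokker--Planck equation for \eqref{eq:SDE} with the additional velocity drift $b+\bA\Xi$, which we set to zero where $F=0$. The superposition principle gives a weak solution $\bQ$ of the modified equation with marginals $F_t$. It is transversal by Bulinskaya's lemma.

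Let $W$ be its driving Brownian motion, and put $\phi\coloneqq(2\bA)^{-1/2}(b+\bA\Xi)$. Since $\bA$ and $\bA^{-1}$ grow at most polynomially, $\E_\bQ\int_0^T|\phi|^2dt<\infty$. Define
\[
 D(t)\coloneqq\exp\Bigl(-\int_0^t\phi\cdot dW-\frac12\int_0^t|\phi|^2ds\Bigr),\qquad
 \tau_k\coloneqq\inf\Bigl\{t\le T:\int_0^t|\phi|^2ds\ge k\Bigr\},
\]
with $\inf\emptyset=\infty$. By Girsanov's theorem, under $D(\tau_k\wedge T)\,\bQ$ the process solves \eqref{eq:SDE} up to time $\tau_k\wedge T$. By Proposition~\ref{prop:wp}, this measure coincides on $\{\tau_k=\infty\}$ with $\frac{dF_0}{d\pi}(x(0),v(0))\,\bP_N$. Since $\bQ(\tau_k=\infty)\to1$, we conclude that $\bQ\ll\bP_N$ and that, $\bQ$-almost surely,
\[
 \log\frac{d\bQ}{d\bP_N}=\log\frac{dF_0}{d\pi}(x(0),v(0))+\int_0^T\phi\cdot dW+\frac12\int_0^T|\phi|^2dt .
\]
Taking the expectation under $\bQ$ proves the formula.
\end{proof}

\end{document}
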